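\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\qa}{\mathsf a}
\newcommand{\qx}{\mathsf x}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}

\title{Large $N$ limit of multivariate Bessel functions in fixed- and
high-temperature: full rank}
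\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential growth of the multivariate Bessel function
$B_a(x;\theta)$ when both arguments have $N$ macroscopic coordinates, at every
temperature. If $N\theta\to\infty$, the limit is an integral over the coupling
constant of a static optimal transport problem, in which a transport plan is
penalized through the Schatten $4$-norm of its square root. To our knowledge
this formula is new already for the Harish-Chandra--Itzykson--Zuber integral,
whose limit has been described by a two-point boundary value problem for the
complex Burgers equation. It comes with a polynomial error bound that is uniform
in $\theta$. If $N\theta\to\gamma<\infty$, we prove that a full rank limit
exists and identify it with a control problem for transport plans. This limit
interpolates between entropic optimal transport and the fixed-temperature
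formula. Both results follow from a Feynman--Kac representation of the Bessel
function by random transpositions. As applications, we show that the limiting
energy of an orbital integral is piecewise algebraic for finitely supported
spectra, evaluate the integral over Grassmannians of proportional rank, and
prove a large deviation principle for Gaussian $\beta$-additions at high
temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Take two real $N$-tuples $a$ and $x$, a parameter $\theta=\beta/2>0$, and the
multivariate Bessel function $B_a(x;\theta)$. For $\theta=1/2,1,2$ it is the
orbital integral
\begin{equation}\label{eq:orbital}
 B_a(x;\theta)=\int\exp\bigl(\tr(AUXU^*)\bigr)\dd U,
 \qquad A=\operatorname{diag}(a),\quad X=\operatorname{diag}(x),
\end{equation}
over the orthogonal, unitary or compact symplectic group, with the real part of
the trace in the last case. The case $\theta=1$ is the
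Harish-Chandra--Itzykson--Zuber (HCIZ) integral. This paper asks how large
$B_a(x;\theta)$ is as $N\to\infty$.

The Bessel function is the Laplace kernel of continuous $N$-particle systems,
and products of Bessel functions define $\beta$-addition. Laws of large numbers
\cite{BCG,CX} and the central limit theorems of Xu \cite{Xu} have been
characterized by the Taylor coefficients at $x=0$ of the logarithm of an
averaged Bessel function. Each coefficient is visible with boundedly many
nonzero coordinates of $x$. Large deviations, and the use of
\eqref{eq:orbital} as a partition function in matrix models, require the
\emph{full rank} setting, in which all coordinates of both $a$ and $x$ take
part.

At fixed temperature, the full rank limit was predicted by Matytsin
\cite{Mat94} and established for $\beta=1,2$ by Guionnet and Zeitouni
\cite{GZ02}; see also \cite{Gui04}. Zuber \cite{Zub08} argued that it depends on
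$\beta$ only through a rescaling. Huang and McSwiggen \cite{HM} treated
$\beta\ge1$, and Guionnet and Huang \cite{GH} obtained related limits for Jack
polynomials. In these works the answer is the least action of a path of
measures, and computing it means solving a complex Burgers equation with data
at both ends. Near the origin there is also the topological expansion of
\cite{GGPN,CD,CX}. Simple formulas are available when $x$ has small rank, where
the limit is an integrated $R$-transform \cite{GM05}.

In the high-temperature regime $N\theta\to\gamma$, the rank one and finite rank
limits were found in \cite{MP22,BCG}, and the second order terms are the subject
of \cite{Xu}. There it is shown that all genera of the topological expansion
contribute. We know of no full rank result for $\gamma>0$. At $\theta=0$ the
Bessel function is a permanent, whose growth is given by entropic optimal
transport \cite{Tra08,Muk16}.

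We treat all temperatures by one method, without any smallness or regularity
assumption on the spectra. At fixed temperature the existence of the limit is
not new. The new points there are the formula, which involves neither paths nor
a differential equation, and the error bound. At high temperature the existence
of the limit is also new. We do not settle the conjecture that $\beta$-addition
preserves positivity, and nothing below uses it.

\subsection{Main results}

Write $\mu_a=\frac1N\sum_r\delta_{a_r}$. For probability measures $\mu,\nu$ on
$\R$, let $\qa,\qx:[0,1]\to\R$ be their quantile functions. Let $\DS$ be the set
of \emph{doubly stochastic densities}, that is, of functions $f\ge0$ on $[0,1]^2$
whose two marginals are identically $1$. Such an $f$ is a transport plan between
$\mu$ and $\nu$, with correlation
\[
 \langle\qa\qx,f\rangle:=\iint\qa(u)\,\qx(v)\,f(u,v)\dd u\dd v .
\]

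\medskip
\noindent\textbf{Fixed temperature.}

\begin{definition}\label{def:fixed}
For $f\in\DS$, let $M$ be the integral operator with kernel $\sqrt f$, and put
\begin{equation}\label{eq:Q}
 Q(f):=\tr\,(MM^*)^2
 =\iint\left(\int\sqrt{f(u,v)f(u,v')}\dd u\right)^{2}\dd v\dd v'.
\end{equation}
For compactly supported $\mu,\nu$ and $t\ge0$, define
\begin{equation}\label{eq:Lambda}
 \Lambda_t(\mu,\nu):=\sup_{f\in\DS}
 \left\{t\,\langle\qa\qx,f\rangle-\frac{1-Q(f)}2\right\},
 \qquad
 I(\mu,\nu):=\int_0^1\Lambda_t(\mu,\nu)\,\frac{\dd t}{t}.
\end{equation}
\end{definition}

Since $\tr MM^*=1$, we have $0\le Q(f)\le1$, and $Q=1$ for the independent plan
$f\equiv1$. Hence $|\Lambda_t|\le t\|\qa\|_\infty\|\qx\|_\infty$ and the integral
converges.

\begin{theorem}[Fixed-temperature limit]\label{thm:fixed}
For every $L>0$ there is a constant $C_L$ with the following property. If
$N\ge2$, $\gamma:=N\theta\ge2$ and $a,x\in[-L,L]^N$, then
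\begin{equation}\label{eq:main-fixed}
 \left|\frac1{\theta N^2}\log B_a(N\theta x;\theta)-I(\mu_a,\mu_x)\right|
 \le C_L\left(\frac{\log N}{N^{1/3}}+\sqrt{\frac{\log\gamma}{\gamma}}\right).
\end{equation}
\end{theorem}

The right-hand side tends to zero whenever $N\to\infty$ and $N\theta\to\infty$.
So the theorem covers every fixed $\beta>0$, the freezing regime
$\beta\to\infty$, and all intermediate temperatures. In particular, $I$ is the
limit of \cite{Mat94,GZ02}.

\medskip
\noindent\textbf{High temperature.}

Here a single plan is replaced by a plan that evolves through exchanges of
partners. For a function $\varphi$ on $[0,1]^2$, set
\[
 \nabla\varphi(u,v,u',v'):=\varphi(u',v)+\varphi(u,v')-\varphi(u,v)-\varphi(u',v').
\]
For nonnegative functions $q,r$, set $\HH(q\,|\,r):=\int\bigl(q\log\frac qr-q+r\bigr)$.
This is nonnegative, and it is infinite unless $q=0$ almost everywhere on
$\{r=0\}$.

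\begin{definition}\label{def:high}
A \emph{swap flow} is a measurable family $(f_s,q_s)_{s\ge0}$, with $f_s\in\DS$
and $q_s\ge0$ on $[0,1]^4$, such that $\int q_s$ is locally integrable in $s$
and
\[
 \int\varphi f_s=\int\varphi f_0+\int_0^s\!\!\int\nabla\varphi\;q_r\dd r
\]
for all $s$ and all bounded measurable $\varphi$. Let $\gamma\ge0$, let $\mu$ be
compactly supported, and let $\nu$ have a finite first moment. Define
\begin{equation}\label{eq:F}
 F_\gamma(\mu,\nu):=\sup\left\{
 \int_0^\infty e^{-s}\langle\qa\qx,f_s\rangle\dd s-\int f_0\log f_0
 -\int_0^\infty\HH\Bigl(q_s\,\Big|\,\frac\gamma2\,f_s\otimes f_s\Bigr)\dd s\right\},
\end{equation}
where the supremum is over all swap flows.
\end{definition}

\begin{theorem}[High-temperature limit]\label{thm:high}
Let $N\theta\to\gamma\in[0,\infty)$. Suppose that the tuples $a=a(N)$ are
uniformly bounded, that $\mu_a\to\mu$ weakly, and that $\mu_x\to\nu$ in the
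Wasserstein distance $W_1$. Then
\[
 \lim_{N\to\infty}\frac1N\log B_a(x;\theta)=F_\gamma(\mu,\nu).
\]
\end{theorem}

For $\gamma=0$, a flow of finite cost is constant. Then \eqref{eq:F} becomes the
entropic transport problem
$F_0=\sup_f\{\langle\qa\qx,f\rangle-\int f\log f\}$.

\subsection{Applications}

We give four applications in Section~\ref{sec:app}.

First, $\Lambda_t/t$ is the limit of the mean energy $\frac1N\tr(AUXU^*)$ at
coupling $t$. So the energy is the value of one transport problem. It follows
that $t$ times the energy is convex in $t$, and that the energy increases when a
spectrum increases in majorization order. If $\mu$ and $\nu$ have finitely many
atoms, the energy is piecewise algebraic and there are only finitely many phase
transitions.

Second, if $X$ is a projection of proportional rank and $A$ is arbitrary, the
transport problem reduces to two scalar variables. The Gross--Witten--Wadia
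transition \cite{GW80,Wad80} is a special case. It occurs when the optimal plan
loses full support.

Third, at high temperature we prove a large deviation principle for the
$\beta$-addition of an arbitrary bounded spectrum and a Gaussian
$\beta$-ensemble.

Fourth, $F_\gamma$ is continuous in $\gamma\ge0$, and after rescaling it
converges to $I$ as $\gamma\to\infty$, with an explicit rate. This is the full
rank analogue of the transitions for cumulants in \cite{BCG} and for covariances
in \cite{Xu}.

\subsection*{}\vspace{-3em}
\subsection{Methodology}

Restricted to a ray $t\mapsto tx$, the eigenvalue equations of the Dunkl kernel
close into a linear system indexed by permutations. This system is classical;
see \cite{dJ93,RdJ02}. We read it as a backward equation for the random
transposition walk on $S_N$, run in the time $s=-\log t$. Then $B_a(x;\theta)$
becomes an exponential moment of this walk (Proposition~\ref{prop:FK}).

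Each coordinate takes part in about $N\theta$ transpositions per unit time. If
$N\theta\to\infty$, the walk is fast compared with the change of $t$. The
exponential moment is then governed, at each $t$, by the top eigenvalue of a
self-adjoint mean-field operator. This eigenvalue is asymptotic to
$\theta N^2\Lambda_t$, and $Q(f)$ is the expectation of a transposition in a
product state. The use of product states follows the theory of mean-field
quantum spin systems \cite{Lie73,RW89}. If $N\theta$ stays bounded, the two time
scales are comparable and the whole trajectory matters. There we adapt the
standard large deviation argument for particle systems with binary collisions;
compare \cite{Leo95}. Complete proofs are given in both cases.

Section~\ref{sec:prelim} sets up the random walk. Section~\ref{sec:eigen}
estimates the top eigenvalue. Sections~\ref{sec:fixed} and~\ref{sec:high} prove
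Theorems~\ref{thm:fixed} and~\ref{thm:high}, and Section~\ref{sec:app} contains
the applications.

\medskip
\noindent\textbf{Notation.}
We write $[m]=\{1,\dots,m\}$. The symbols $C_L$ and $O_L(\cdot)$ involve
constants that depend only on $L$ and may change from line to line. For measures
on $\R$, the distance $W_1$ is the $L^1$ distance between quantile functions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dunkl operators and multivariate Bessel functions}

Let $s_{rr'}$ exchange the variables $x_r$ and $x_{r'}$, and let
\[
 \D_r=\frac{\partial}{\partial x_r}
 +\theta\sum_{r'\ne r}\frac{1-s_{rr'}}{x_r-x_{r'}},\qquad r\in[N].
\]
We use the following facts from \cite{Opd93}; see also \cite{Ros03}. For
$\theta>0$ there is an entire function $E(a,x)$ on $\C^N\times\C^N$, the Dunkl
kernel, such that
\[
 \D_rE(a,\cdot)=a_rE(a,\cdot),\qquad E(a,0)=1,\qquad
 E(wa,wx)=E(a,x)\quad(w\in S_N).
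\]
The Bessel function is $B_a(x;\theta)=\frac1{N!}\sum_{w\in S_N}E(wa,x)$. It is
symmetric in $a$ and in $x$.

\subsection{Random transpositions}

For $\sigma\in S_N$ and a function $\psi$ on $S_N$, put
\[
 V(\sigma):=\sum_{r=1}^Na_{\sigma(r)}x_r,\qquad
 \G\psi(\sigma):=\theta\sum_{r<r'}\bigl(\psi(\sigma\circ(r\,r'))-\psi(\sigma)\bigr).
\]
Let $(\sigma_s)_{s\ge0}$ be the Markov chain with generator $\G$ and with
$\sigma_0$ uniform on $S_N$.

\begin{proposition}\label{prop:FK}
For all $a,x\in\R^N$ and $\theta>0$,
\begin{equation}\label{eq:FK}
 B_a(x;\theta)=\E\exp\left(\int_0^\infty e^{-s}\,V(\sigma_s)\dd s\right).
\end{equation}
\end{proposition}

\begin{proof}
Write $a^\sigma=(a_{\sigma(1)},\dots,a_{\sigma(N)})$ and
$u(s,\sigma)=E(a^\sigma,e^{-s}x)$. We have
\[
 \sum_rx_r\D_r=\sum_rx_r\frac{\partial}{\partial x_r}
 +\theta\sum_{r<r'}(1-s_{rr'}).
\]
Apply this operator to $E(a^\sigma,\cdot)$ and evaluate at $e^{-s}x$. By
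equivariance, $s_{rr'}$ replaces $\sigma$ with $\sigma\circ(r\,r')$. We obtain
\[
 \partial_su+\G u+e^{-s}Vu=0 .
\]
Therefore $u(s,\sigma_s)\exp\bigl(\int_0^se^{-r}V(\sigma_r)\dd r\bigr)$ is a
bounded martingale. Its mean at $s=0$ is $B_a(x;\theta)$, and
$u(s,\sigma)\to1$ as $s\to\infty$.
\end{proof}

\begin{lemma}\label{lem:lip}
Let $(\mu,\nu)$ and $(\mu',\nu')$ have quantile functions $(\qa,\qx)$ and
$(\qa',\qx')$, and put
\[
 d:=\|\qa\|_\infty\|\qx-\qx'\|_1+\|\qx'\|_\infty\|\qa-\qa'\|_1 .
\]
Each of $\Lambda_t/t$, $I$ and $F_\gamma$ differs by at most $d$ between the two
pairs. If the four measures are empirical measures of increasing $N$-tuples, then
$\max_\sigma|V(\sigma)-V'(\sigma)|\le Nd$, and
$|\log B_a(x;\theta)-\log B_{a'}(x';\theta)|\le Nd$.
\end{lemma}

\begin{proof}
Write $\qa\qx-\qa'\qx'=\qa(\qx-\qx')+(\qa-\qa')\qx'$. Integrating against
$f\in\DS$, or summing along a permutation, gives the bounds on the correlation
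and on $V$. The rest follows from the definitions and from \eqref{eq:FK}.
\end{proof}

\subsection{Contingency tables}\label{sec:tables}

Let $m\le N$. Split $[N]$ into consecutive intervals $I_1,\dots,I_m$ of sizes
$N_i\in\{\lfloor N/m\rfloor,\lceil N/m\rceil\}$. We call $(a,x)$ an
\emph{$m$-block pair} if $a$ and $x$ are increasing and take constant values
$\alpha_i$ and $\xi_i$ on each $I_i$. The \emph{table} of $\sigma$ is the array
\[
 n_{ij}(\sigma):=\#\{r\in I_j:\sigma(r)\in I_i\}.
\]
For an $m$-block pair, $V=\sum_{i,j}\alpha_i\xi_jn_{ij}$.

The table of $\sigma_s$ is itself a Markov chain. For $c=(i,j,k,l)\in[m]^4$, it
jumps by
\begin{equation}\label{eq:rates}
 e_c:=\delta_{kj}+\delta_{il}-\delta_{ij}-\delta_{kl}
 \qquad\text{at rate}\qquad\frac\theta2\,n_{ij}n_{kl},
\end{equation}
where $\delta_{ij}$ is the array with a single $1$ in position $(i,j)$. If $i=k$
or $j=l$, then $e_c=0$ and we call $c$ \emph{null}. Null jumps do not change the
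chain, and keeping them makes the total rate equal to $\theta N^2/2$. The chain
is reversible with respect to the law of the table of a uniform permutation,
\begin{equation}\label{eq:stationary}
 P(n)=\frac{\prod_iN_i!\,\prod_jN_j!}{N!\,\prod_{i,j}n_{ij}!}
 \ge\frac{\prod_iN_i!}{N!}\ge m^{-N}.
\end{equation}
In particular there are at most $m^N$ tables. Let $P_\tau(n,n')$ denote the
transition probabilities.

\begin{lemma}\label{lem:connect}
Let $\gamma=N\theta$. Any two tables satisfy
$P_{2/\gamma}(n,n')\ge e^{-3N}m^{-4N}$.
\end{lemma}

\begin{proof}
Every permutation is a product of two involutions. So it suffices to prove
\[
 P_{1/\gamma}\bigl(n(\sigma),n(\sigma\iota)\bigr)\ge e^{-3N/2}m^{-2N}
\]
for every $\sigma$ and every involution $\iota$.

Suppose that $\iota$ consists of $k\le N/2$ disjoint transpositions $(r\,r')$,
with $r<r'$. Classify them by the four blocks containing $\sigma(r)$, $r$,
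$\sigma(r')$ and $r'$. Let $k_c$ be the size of class $c\in[m]^4$. Within each
class, rematch the elements $r$ with the elements $r'$ in an arbitrary way. This
gives $\prod_ck_c!\ge k!\,m^{-4k}$ distinct involutions $\iota'$ with
$n(\sigma\iota')=n(\sigma\iota)$.

During time $1/\gamma$, the walk performs a prescribed sequence of $k$
transpositions, and no others, with probability at least $e^{-N/2}N^{-k}/k!$.
Each $\iota'$ arises from $k!$ sequences. The transition probability is
therefore at least
\[
 e^{-N/2}N^{-k}\,k!\,m^{-4k}
 \ge e^{-N/2}\Bigl(\frac k{eN}\Bigr)^km^{-2N}\ge e^{-3N/2}m^{-2N}.\qedhere
\]
\end{proof}

\section{The top eigenvalue}\label{sec:eigen}

In this section and the next, $\gamma=N\theta$. For $t\in[0,1]$, let
$\lambda_t(a,x)$ be the largest eigenvalue of the self-adjoint operator
\[
 H_t:=\gamma t\,V+\G\qquad\text{on }\ell^2(S_N).
\]
It does not change when $a$ or $x$ is permuted.

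For an $m$-block pair, $H_t$ commutes with left and right multiplication by
permutations that preserve the blocks. Its Perron--Frobenius eigenvector is
unique, so it depends only on the table. Hence $\lambda_t$ is also the largest
eigenvalue of the corresponding operator on $L^2(P)$, which we again call $H_t$.

\begin{proposition}\label{prop:eigen}
Let $a,x\in[-L,L]^N$ and $t\in[0,1]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have
$\lambda_t(a,x)/(\gamma N)\ge\Lambda_t(\mu_a,\mu_x)-2L^2N^{-1/2}$.
\item If $(a,x)$ is an $m$-block pair and $m^2\le N$, then
$\lambda_t(a,x)/(\gamma N)\le\Lambda_t(\mu_a,\mu_x)+C_Lm^2/N$.
\end{enumerate}
\end{proposition}

\subsection{Lower bound}

Let $\qa,\qx$ be the quantile functions of $\mu_a,\mu_x$, and fix $f\in\DS$. Take
independent points $(U_r,W_r)$, $r\in[N]$, with density $f$. Define random tuples
$a'_r=\qa(U_r)$ and $x'_r=\qx(W_r)$. Let $V'$ and $H_t'$ be built from them, and
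consider the trial function
\[
 \psi(\sigma):=\prod_{r=1}^N\sqrt{f(U_{\sigma(r)},W_r)},\qquad
 Z:=\sum_\sigma\psi(\sigma)^2 .
\]
The joint density of the points is $\psi(\mathrm{id})^2$, so $Z>0$ almost surely.
The expected Rayleigh quotient of $\psi$ is
\[
 \sum_\sigma\int_{\{Z>0\}}\frac{\psi(\mathrm{id})^2}{Z}\,
 \psi(\sigma)\,(H'_t\psi)(\sigma)\dd U\dd W .
\]
In the term indexed by $\sigma$, rename $U_{\sigma(r)}$ as $U_r$. This leaves $Z$
unchanged. It turns $\psi(\sigma)(H_t'\psi)(\sigma)$ into
$\psi(\mathrm{id})(H_t'\psi)(\mathrm{id})$, and $\psi(\mathrm{id})^2$ into
$\psi(\sigma^{-1})^2$. The sum over $\sigma$ now cancels the denominator, so
\[
 \E\,\lambda_t(a',x')\ge\int\psi(\mathrm{id})\,(H_t'\psi)(\mathrm{id})\dd U\dd W .
\]
We have $\int\psi(\mathrm{id})^2V'(\mathrm{id})=N\langle\qa\qx,f\rangle$. For
every transposition,
\[
 \int\psi(\mathrm{id})\,\psi((r\,r'))
 =\int\sqrt{f(u,v)f(u',v')f(u',v)f(u,v')}=Q(f).
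\]
Since $\theta\binom N2\le\gamma N/2$ and $Q(f)\le1$, it follows that
\begin{equation}\label{eq:trial}
 \E\,\lambda_t(a',x')\ge
 \gamma N\left(t\langle\qa\qx,f\rangle-\frac{1-Q(f)}2\right).
\end{equation}

The $a'_r$ are independent with law $\mu_a$. At each point of $[-L,L]$, their
empirical distribution function has standard deviation at most $1/(2\sqrt N)$.
Hence $\E\,W_1(\mu_{a'},\mu_a)\le L/\sqrt N$, and the same holds for $x'$. Sorting
the tuples and using the bound on $V$ in Lemma~\ref{lem:lip}, we get
\[
 \E\,|\lambda_t(a',x')-\lambda_t(a,x)|\le2L^2\gamma\sqrt N .
\]
Combine this with \eqref{eq:trial} and take the supremum over $f$. This proves
part~(a). \qed

\subsection{Upper bound}

Let $\psi\ge0$ be a unit vector in $L^2(P)$, and put $\phi=\sqrt P\,\psi$, so that
$\sum_n\phi(n)^2=1$. For a non-null $c=(i,j,k,l)$, set
\[
 w(n,c):=\sqrt{n_{ij}\,n_{kl}\,(n_{kj}+1)(n_{il}+1)} .
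\]
By \eqref{eq:rates} and \eqref{eq:stationary},
\[
 \langle\psi,\G\psi\rangle_P=\frac\theta2\sum_n\sum_{c\text{ non-null}}
 \Bigl(w(n,c)\,\phi(n)\phi(n+e_c)-n_{ij}n_{kl}\,\phi(n)^2\Bigr).
\]
The reverse of the jump $c$ is $\bar c=(k,j,i,l)$, and
$w(n+e_c,\bar c)=w(n,c)$ whenever the jump is possible. So the inequality
$2\phi(n)\phi(n')\le\phi(n)^2+\phi(n')^2$ gives
\begin{equation}\label{eq:schur}
 \lambda_t\le\max_n\left\{\gamma t\sum_{i,j}\alpha_i\xi_jn_{ij}
 +\frac\theta2\sum_{c\text{ non-null}}\bigl(w(n,c)-n_{ij}n_{kl}\bigr)\right\}.
\end{equation}

Fix $n$, and put $\widetilde N=N+m^2$ and $p_{ij}=(n_{ij}+1)/\widetilde N$. The
quantity $\widetilde N^2\sqrt{p_{ij}p_{kl}p_{kj}p_{il}}$ is at least $w(n,c)$ for
non-null $c$, and at least $n_{ij}n_{kl}$ for null $c$. Therefore the last sum in
\eqref{eq:schur} is at most
\[
 \widetilde N^2\sum_{i,j,k,l}\sqrt{p_{ij}p_{kl}p_{kj}p_{il}}-N^2
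 =\widetilde N^2Q(f)-N^2 .
\]
Here $[0,1]$ is cut into consecutive intervals of lengths
$(N_i+m)/\widetilde N$, and $f\in\DS$ is the step density with mass $p_{ij}$ in
cell $(i,j)$.

Let $\qa',\qx'$ take the values $\alpha_i,\xi_i$ on these intervals. The endpoints
of the intervals differ by at most $m^2/N$ from those of the partition with
lengths $N_i/N$. So $\qa'$ and $\qx'$ are within $2Lm^2/N$ in $L^1$ of the
quantile functions of $\mu_a$ and $\mu_x$. Also
$\sum_{i,j}|p_{ij}-n_{ij}/N|\le2m^2/N$ and $\widetilde N^2/N^2\le1+3m^2/N$. After
division by $\gamma N=\theta N^2$, the expression in braces in \eqref{eq:schur} is
thus at most
\[
 t\langle\qa'\qx',f\rangle-\frac{1-Q(f)}2+C_L\frac{m^2}N .
\]
By Lemma~\ref{lem:lip}, this is at most $\Lambda_t(\mu_a,\mu_x)+C_Lm^2/N$. This
proves part~(b). \qed

\section{Fixed-temperature limit}\label{sec:fixed}

We prove Theorem~\ref{thm:fixed} in four steps. Put
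\[
 \Gamma=\min(\gamma,N),\qquad
 m=\bigl\lfloor\min(N^{1/3},\gamma)\bigr\rfloor,\qquad
 J=\bigl\lceil\sqrt{\Gamma/\log\Gamma}\,\bigr\rceil .
\]
Then $m^2\le N$, $m\le\Gamma$ and $2\le J\le\Gamma$.

\medskip
\noindent\textbf{Step 1. Reduction to blocks.}
Sort $a$ and $x$, and replace their entries on each $I_i$ by the first entry in
$I_i$. Each empirical measure moves by at most $4L/m$ in $W_1$. By
Lemma~\ref{lem:lip}, both terms on the left of \eqref{eq:main-fixed} change by
$O_L(1/m)$. From now on, $(a,x)$ is an $m$-block pair.

\medskip
\noindent\textbf{Step 2. Freezing the coupling constant.}
For $j\in[J]$ let $t_j=(j/J)^2$. For $j\ge2$ let
$\Delta_j=\log(t_j/t_{j-1})$, so that
\[
 \frac2J\le\Delta_j\le\frac4j,\qquad
 \sum_{j=2}^J\Delta_j=2\log J,\qquad
 t_1+\sum_{j=2}^J(t_j-t_{j-1})\Delta_j\le\frac9J .
\]
Apply \eqref{eq:FK} to $B_a(\gamma x;\theta)$. Replace $e^{-s}$ by $t_j$ when
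$t_{j-1}<e^{-s}\le t_j$, and by $0$ when $e^{-s}\le t_1$. Since $|V|\le NL^2$, the
Feynman--Kac formula gives
\begin{equation}\label{eq:frozen}
 \log B_a(\gamma x;\theta)=\log\mathcal Z+O_L\Bigl(\frac{\gamma N}J\Bigr),
 \qquad
 \mathcal Z:=\bigl\langle1,\,e^{\Delta_JH_{t_J}}\cdots e^{\Delta_2H_{t_2}}1\bigr\rangle_P .
\end{equation}
The function $t\mapsto\Lambda_t$ is $L^2$-Lipschitz and $|\Lambda_t|\le tL^2$. So
in the same way,
\begin{equation}\label{eq:riemann}
 \sum_{j=2}^J\Delta_j\Lambda_{t_j}(\mu_a,\mu_x)=I(\mu_a,\mu_x)+O_L(1/J).
\end{equation}

\medskip
\noindent\textbf{Step 3. Comparison with the top eigenvalues.}
We claim that
\begin{equation}\label{eq:adiabatic}
 \sum_{j=2}^J\Delta_j\lambda_{t_j}-C_L\,JN\log(2m)
 \le\log\mathcal Z\le\sum_{j=2}^J\Delta_j\lambda_{t_j}.
\end{equation}
The upper bound holds because the operator norm of $e^{\Delta H_t}$ is
$e^{\Delta\lambda_t}$.

For the lower bound, regard $e^{\tau H_t}$ as a matrix indexed by tables. Its
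entries are nonnegative. Let $\delta=2/\gamma$, which is at most $\Delta_j$
because $J\le\gamma$. By Lemma~\ref{lem:connect}, all tables $n,n'$ satisfy
\[
 e^{\delta H_t}(n,n')\ge e^{-2NL^2}P_\delta(n,n')\ge e^{-C_LN\log(2m)} .
\]
The trace of $e^{(\Delta_j-\delta)H_{t_j}}$ is at least
$e^{(\Delta_j-\delta)\lambda_{t_j}}$, and there are at most $m^N$ tables. Also
$\delta\lambda_{t_j}\le2NL^2$. Hence some table $n^{(j)}$ satisfies
\[
 e^{(\Delta_j-\delta)H_{t_j}}\bigl(n^{(j)},n^{(j)}\bigr)
 \ge m^{-N}e^{\Delta_j\lambda_{t_j}-2NL^2}.
\]
Multiplying the last two bounds, we get for every table $n$
\[
 e^{\Delta_jH_{t_j}}\bigl(n,n^{(j)}\bigr)
 \ge\exp\bigl(\Delta_j\lambda_{t_j}-C_LN\log(2m)\bigr).
\]
In the matrix product defining $\mathcal Z$, keep only the terms that pass
through $n^{(J)},\dots,n^{(2)}$. This proves \eqref{eq:adiabatic}.

\medskip
\noindent\textbf{Step 4. Collecting the errors.}
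Combine Step~1, Eqns.~\eqref{eq:frozen}--\eqref{eq:adiabatic} and
Proposition~\ref{prop:eigen}. The left-hand side of \eqref{eq:main-fixed} is at
most
\[
 C_L\left(\frac1m+\frac1J+\frac{J\log(2m)}\gamma
 +\Bigl(\frac{m^2}N+\frac1{\sqrt N}\Bigr)\log J\right).
\]
With our choice of $m$ and $J$, this is at most
$C_L\bigl(N^{-1/3}\log N+\sqrt{\log\Gamma/\Gamma}\bigr)$. If $\Gamma=N$, the second
term is absorbed by the first. This proves Theorem~\ref{thm:fixed}. \qed

\section{High-temperature limit}\label{sec:high}

We now prove Theorem~\ref{thm:high}. Write $\gamma_N=N\theta$, so that
$\gamma_N\to\gamma$.

\subsection{Reduction to tables}

Truncate $\qx$ at a large level, and then average $\qa$ and $\qx$ over the
intervals of the uniform $m$-partition of $[0,1]$. The quantity $d$ of
Lemma~\ref{lem:lip} tends to zero if first $m$ and then the truncation level tend
to infinity. So it suffices to treat the case where $m$ is fixed and $(a,x)$ is
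an $m$-block pair whose values $\alpha_i,\xi_j\in[-L,L]$ do not depend on $N$. The
limiting quantile functions are then step functions on the uniform partition.

For a nonnegative $m\times m$ array $p$ of total mass one, put
\[
 v(p)=\sum_{i,j}\alpha_i\xi_jp_{ij},\qquad
 h(p)=\sum_{i,j}p_{ij}\log(m^2p_{ij}),\qquad
 R(p)(c)=\frac\gamma2\,p_{ij}p_{kl}.
\]
Let $R_N$ be defined in the same way with $\gamma_N$. A \emph{table flow} on
$[0,S]$ consists of nonnegative arrays $p_s$ with all row and column sums equal to
$1/m$, and nonnegative integrable rates $q_s(c)$, such that
\[
 p_s=p_0+\int_0^s\sum_cq_r(c)\,e_c\dd r .
\]
Let $F^S$ be the supremum, over all table flows, of
\begin{equation}\label{eq:table-value}
 \int_0^Se^{-s}v(p_s)\dd s-h(p_0)-\int_0^S\HH\bigl(q_s\,|\,R(p_s)\bigr)\dd s .
\end{equation}

We claim that $|F^S-F_\gamma(\mu,\nu)|\le L^2e^{-S}$. Given a swap flow, take the
masses of $f_s$ and $q_s$ in the cells of the partition. This gives a table flow
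with the same correlations, and by the log-sum inequality neither entropy term
increases. Conversely, a table flow can be continued beyond time $S$ at zero cost
by taking $q_s=R(p_s)$. The continuation solves
$\dot p_{ij}=\gamma(m^{-2}-p_{ij})$, so it exists for all times. The corresponding
step densities form a swap flow with the same cost. This proves the claim.

Let $p^N_s=n(\sigma_s)/N$, and define
\[
 Z_N^S:=\E\exp\left(N\int_0^Se^{-s}v(p^N_s)\dd s\right).
\]
By \eqref{eq:FK}, $|\log B_a(x;\theta)-\log Z_N^S|\le NL^2e^{-S}$. It remains to
prove that, for each fixed $S$,
\begin{equation}\label{eq:goal}
 \frac1N\log Z_N^S\longrightarrow F^S .
\end{equation}
We will use two facts. By \eqref{eq:rates}, $p^N$ jumps by $e_c/N$ at rate
$NR_N(p^N)(c)$. By \eqref{eq:stationary} and Stirling's formula, uniformly over
tables $n$,
\begin{equation}\label{eq:stirling}
 P(n)=\exp\bigl(-Nh(n/N)+o(N)\bigr).
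\end{equation}

\subsection{Upper bound}

Let $\Xi^N$ be the measure on $[0,S]\times[m]^4$ with an atom of mass $1/N$ at the
time and type of each jump, null jumps included. The number of jumps is Poisson
with mean $N\gamma_NS/2$. Hence, for $K$ large, the event that $\Xi^N$ has mass
greater than $K$ contributes at most $e^{-N(L^2+1)}$ to $Z^S_N$. This is
negligible, since $F^S\ge-L^2$.

Let $\mathcal K$ be the set of pairs $(p_0,\Xi)$ with the following properties:
$p_0$ is a nonnegative array of mass one, $\Xi$ is a measure of mass at most $K$,
and
\[
 p_s:=p_0+\sum_c\Xi\bigl([0,s]\times\{c\}\bigr)\,e_c
\]
is nonnegative for almost every $s$. Give measures the weak topology. Convergence
of pairs implies bounded convergence of $p_s$ for almost every $s$. So
$\mathcal K$ is compact, and time integrals of polynomials in $p_s$ are continuous
on it.

For a continuous function $g$ on $[0,S]\times[m]^4$, set
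\[
 \Phi_g(p_0,\Xi):=\int g\dd\Xi
 -\int_0^S\sum_c\bigl(e^{g(s,c)}-1\bigr)R(p_s)(c)\dd s .
\]
The exponential martingale of the jump process, together with $\gamma_N\to\gamma$,
gives
\[
 \E\bigl[\exp\bigl(N\Phi_g(p_0^N,\Xi^N)\bigr)\,\big|\,p_0^N\bigr]=e^{o(N)}
\]
uniformly in $p_0^N$.

Fix $(p_0,\Xi)\in\mathcal K$, $g$ and $\varepsilon>0$. Use Chebyshev's inequality,
Eqn.~\eqref{eq:stirling}, and the fact that the number of tables is polynomial in
$N$. We find a neighborhood of $(p_0,\Xi)$ whose contribution to $Z_N^S$ is, for
large $N$, at most
\[
 \exp N\left(\int_0^Se^{-s}v(p_s)\dd s-h(p_0)-\Phi_g(p_0,\Xi)+\varepsilon\right).
\]
If the row and column sums of $p_0$ are not all $1/m$, a small neighborhood
contributes nothing for large $N$.

By the dual formula for relative entropy, $\sup_g\Phi_g(p_0,\Xi)$ equals
$\int_0^S\HH(q_s\,|\,R(p_s))\dd s$ if $\Xi$ has a density $q_s(c)$ in time, and is
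infinite otherwise. So every point of $\mathcal K$ has a neighborhood that
contributes at most $e^{N(F^S+2\varepsilon)}$. Finitely many of these cover
$\mathcal K$. Hence $\limsup\frac1N\log Z_N^S\le F^S$.

\subsection{Lower bound}

Fix a table flow $(p,q)$ of finite cost. We show that
$\liminf\frac1N\log Z_N^S$ is at least its value \eqref{eq:table-value}.

If $\gamma=0$, the flow is constant. By continuity of $h$ we may assume that $p_0$
has positive entries. Choose tables $n^N$ with $n^N/N\to p_0$, by rounding the
entries outside the last row and column. The probability of starting at $n^N$ and
making no jump is $\exp(-Nh(p_0)+o(N))$, which gives the bound.

Now let $\gamma>0$. Let $p^*$ be the constant array $m^{-2}$, and define
\[
 p^\varepsilon=(1-\varepsilon)p+\varepsilon p^*,\qquad
 q^\varepsilon=(1-\varepsilon)q+\varepsilon R(p^*).
\]
This is a table flow, because $\sum_ce_c=0$. We have
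$R(p^\varepsilon)\ge(1-\varepsilon)^2R(p)+\varepsilon^2R(p^*)$. So the log-sum
inequality yields, at each time,
\[
 \sum_cq^\varepsilon\log\frac{q^\varepsilon}{R(p^\varepsilon)}
 \le(1-\varepsilon)\sum_cq\log\frac q{(1-\varepsilon)R(p)}
 +\frac{\varepsilon\gamma}2\log\frac1\varepsilon .
\]
All the arrays $R(\cdot)$ have total mass $\gamma/2$. Thus the value of
$(p^\varepsilon,q^\varepsilon)$ is at least the value of $(p,q)$ minus $o(1)$ as
$\varepsilon\to0$. We may therefore assume that all entries of $p_s$ and $q_s$ are
bounded below by a positive constant. Finiteness of the cost then implies that
$q\,|\log q|$ is integrable.

Choose tables $n^N$ with $n^N/N\to p_0$, and let $\PP$ be the law of the chain
started from $n^N$. Let $\widetilde\PP$ be the law with the same starting point
under which jumps of the different types $c$ arrive as independent Poisson
processes of intensities $Nq_s(c)\dd s$. By the law of large numbers,
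$\sup_{s\le S}|p^N_s-p_s|\to0$ in $\widetilde\PP$-probability. On trajectories
close to $p$ all entries stay positive, so these trajectories are possible under
$\PP$. On them,
\[
 \frac1N\log\frac{\mathrm d\widetilde\PP}{\mathrm d\PP}
 =\int\log\frac{q_s(c)}{R_N(p^N_{s-})(c)}\dd\Xi^N
 -\int_0^S\sum_c\bigl(q_s(c)-R_N(p^N_s)(c)\bigr)\dd s .
\]
By the law of large numbers for Poisson integrals, this converges in
$\widetilde\PP$-probability to $\int_0^S\HH(q_s\,|\,R(p_s))\dd s$. Restrict the
expectation defining $Z_N^S$ to the starting point $n^N$ and to the trajectories on
which both convergences hold up to a small error. Changing measure and using
\eqref{eq:stirling} gives the lower bound. This proves \eqref{eq:goal} and
Theorem~\ref{thm:high}. \qed

\section{Applications}\label{sec:app}

\subsection{Energy and phase transitions}

For $t>0$, define the \emph{energy}
\[
 \mathcal E_N(t):=\frac{\mathrm d}{\mathrm dt}\,
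 \frac1{\theta N^2}\log B_a(N\theta tx;\theta).
\]
For $\theta=1/2,1,2$, this is the mean of $\frac1N\tr(AUXU^*)$ under the
probability measure proportional to $\exp(N\theta t\tr(AUXU^*))\dd U$.

\begin{theorem}\label{thm:energy}
Let $N\theta\to\infty$. Suppose that $a$ and $x$ are uniformly bounded, and that
$\mu_a\to\mu$ and $\mu_x\to\nu$ weakly. Then
$\mathcal E_N(t)\to\Lambda_t(\mu,\nu)/t$ for every $t>0$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $t\mapsto\Lambda_t(\mu,\nu)$ is convex. For each $n$, the
function $b\mapsto\Lambda_t(\mu_b,\nu)$ on $\R^n$ is convex and symmetric, and
hence increasing in majorization order.
\item If $\mu$ and $\nu$ have finitely many atoms, of masses $\mu_i$ and $\nu_j$ at
$\alpha_i$ and $\xi_j$, and no other mass, then
\begin{equation}\label{eq:finite}
 \Lambda_t(\mu,\nu)=\max_M\left\{t\sum_{i,j}\alpha_i\xi_jM_{ij}^2
 +\frac12\tr\,(MM^{\mathsf T})^2\right\}-\frac12 .
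\end{equation}
The maximum is over matrices with nonnegative entries such that
$\sum_jM_{ij}^2=\mu_i$ and $\sum_iM_{ij}^2=\nu_j$. In this case $(0,\infty)$ splits
into finitely many intervals, in the interior of each of which the limiting
energy is real-analytic and algebraic in $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:fixed} and Lemma~\ref{lem:lip}, the function
$(\theta N^2)^{-1}\log B_a(N\theta tx;\theta)$ converges to
$\int_0^t\Lambda_r(\mu,\nu)\dd r/r$. It is convex in $t$ by \eqref{eq:FK}, and the
limit is continuously differentiable for $t>0$. Hence the derivatives converge.

The supremum in \eqref{eq:Lambda} is taken over functions that are affine in $t$
and in $\qa$. It is unchanged when the steps of a step function $\qa$ are
permuted. This gives (i).

For (ii), average $f$ in the variable $u$ over each interval on which $\qa$ is
constant. The correlation does not change. By the Cauchy--Schwarz inequality, the
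inner integral in \eqref{eq:Q} does not decrease. The same applies to $v$, since
$Q$ is symmetric in the two variables. So we may restrict to step densities.
Writing their cell masses as $M_{ij}^2$ gives \eqref{eq:finite}. By the
Tarski--Seidenberg theorem, this maximum is a semialgebraic function of $t$. Such
a function is analytic and algebraic outside a finite set.
\end{proof}

\subsection{Integrals over Grassmannians}

\begin{theorem}\label{thm:projection}
Let $\nu=\rho\,\delta_1+(1-\rho)\delta_0$ with $0<\rho<1$. For every compactly
supported $\mu$,
\[
 \Lambda_t(\mu,\nu)=\sup_{\kappa\ge0}\ \inf_{\omega\in\R}
 \left\{\int\left(\frac{ty-\omega}2+\sqrt{\frac{(ty-\omega)^2}4+\kappa^2}\right)
 \mu(\mathrm dy)+\rho\,\omega-\kappa^2\right\}-\rho(1-\rho).
\]
\end{theorem}

\begin{proof}
As in the previous proof, we may average $f$ in $v$ over the two sets on which
$\qx$ is constant. Then $f$ equals $\eta(u)/\rho$ where $\qx=1$, and
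$(1-\eta(u))/(1-\rho)$ where $\qx=0$. Here $0\le\eta\le1$ and $\int\eta=\rho$. By
\eqref{eq:Q},
\[
 \frac{1-Q(f)}2=\rho(1-\rho)-\left(\int\sqrt{\eta(1-\eta)}\right)^2 .
\]
Apply the identity $z^2=\sup_{\kappa\ge0}(2\kappa z-\kappa^2)$, valid for $z\ge0$,
to the last term. For fixed $\kappa$, we then maximize a concave functional of
$\eta$ under the single linear constraint $\int\eta=\rho$. Since $0<\rho<1$,
Lagrange duality applies, with a multiplier $\omega$. The remaining pointwise
maximum is
\[
 \max_{0\le\eta\le1}\bigl\{z\eta+2\kappa\sqrt{\eta(1-\eta)}\bigr\}
 =\frac z2+\sqrt{\frac{z^2}4+\kappa^2},\qquad z=t\qa(u)-\omega .\qedhere
\]
\end{proof}

\begin{example}
Let $\mu=\nu=\frac12(\delta_1+\delta_{-1})$. The step plans are
$f=1+r\,\qa\qx$ with $|r|\le1$, and $Q(f)=1-r^2/2$. Hence
\[
 \Lambda_t=\max_{|r|\le1}\Bigl(tr-\frac{r^2}4\Bigr),\qquad
 \frac{\Lambda_t}t=
 \begin{cases}t,&t\le1/2,\\[2pt] 1-\dfrac1{4t},&t\ge1/2.\end{cases}
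\]
This is the energy of the Gross--Witten--Wadia model \cite{GW80,Wad80}. Its third
order transition occurs when $r$ reaches $1$, so that the optimal plan vanishes on
two of the four cells.
\end{example}

\subsection{Large deviations for Gaussian \texorpdfstring{$\beta$}{beta}-additions}

Let $\mathsf G_N$ be the Gaussian $\beta$-ensemble, with density proportional to
$\prod_{i<j}|c_i-c_j|^{2\theta}e^{-|c|^2/2}$. Dunkl's Gaussian integral identity
(see \cite{Ros03}) states that
\[
 \int B_a(c;\theta)B_c(x;\theta)\,\mathsf G_N(\mathrm dc)
 =e^{(|a|^2+|x|^2)/2}B_a(x;\theta).
\]
So the $\beta$-addition of $a$ and $\mathsf G_N$ is the probability measure
\begin{equation}\label{eq:deformed}
 e^{-|a|^2/2}\,B_a(c;\theta)\,\mathsf G_N(\mathrm dc).
\end{equation}

Let $\theta=\gamma/(N-1)$ with $\gamma>0$. We use the following case of the large
deviation principle of Liu and Wu \cite{LW20}. Under $\mathsf G_N$, the measure
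$\mu_c$ satisfies a large deviation principle with speed $N$ in the $W_1$
topology. Its good rate function is
\[
 \mathcal J_\gamma(\rho)=\operatorname{Ent}\bigl(\rho\,|\,\mathcal N(0,1)\bigr)
 -\gamma\iint\log|y-y'|\,\rho(\mathrm dy)\rho(\mathrm dy')-\mathrm{const},
\]
where $\operatorname{Ent}$ is relative entropy and the constant makes the minimum
zero.

\begin{theorem}\label{thm:ldp}
Let $\theta=\gamma/(N-1)$, let $a$ be uniformly bounded, and let $\mu_a\to\mu$
weakly. Under \eqref{eq:deformed}, the measure $\mu_c$ satisfies a large deviation
principle with speed $N$ in the $W_1$ topology, with good rate function
\[
 \mathcal J_\gamma(\rho)-F_\gamma(\mu,\rho)+\frac12\int y^2\,\mu(\mathrm dy).
\]
\end{theorem}

\begin{proof}
Suppose that $|a_r|\le L$. By Lemma~\ref{lem:lip}, $\frac1N\log B_a(c;\theta)$ is
an $L$-Lipschitz function of $\mu_c$ for $W_1$. Extend it to an $L$-Lipschitz
function on all measures with a finite first moment. By Theorem~\ref{thm:high},
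these functions converge to $F_\gamma(\mu,\cdot)$, uniformly on compact sets.

Moreover $|\log B_a(c;\theta)|\le L\sum_r|c_r|$. Under $\mathsf G_N$, the variable
$|c|^2$ is $\chi^2$-distributed with $(1+\gamma)N$ degrees of freedom. So
$\E\exp(K\sum_r|c_r|)=e^{O(N)}$ for every fixed $K$. This is the moment condition
in Varadhan's lemma, which now gives the large deviation principle for the tilted
measure \eqref{eq:deformed}.
\end{proof}

\subsection{Transitions in \texorpdfstring{$\gamma$}{gamma}}

Let $\gamma\cdot\nu$ denote the image of $\nu$ under multiplication by $\gamma$.

\begin{theorem}\label{thm:transition}
Let $\mu$ and $\nu$ be supported in $[-L,L]$. Then
$\gamma\mapsto F_\gamma(\mu,\nu)$ is continuous on $[0,\infty)$, and for
$\gamma\ge2$,
\[
 \left|\frac1\gamma F_\gamma(\mu,\gamma\cdot\nu)-I(\mu,\nu)\right|
 \le C_L\sqrt{\frac{\log\gamma}\gamma}.
\]
\end{theorem}

\begin{proof}
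Fix tuples $a(N),x(N)\in[-L,L]^N$ whose empirical measures converge to $\mu$ and
$\nu$. For the inequality, take $\theta=\gamma/N$ in Theorem~\ref{thm:fixed}, let
$N\to\infty$, and apply Theorem~\ref{thm:high}.

For continuity, let $\gamma_k\to\gamma$ with $\gamma_k>0$. By
Theorem~\ref{thm:high}, we can choose $N_k\uparrow\infty$ such that
$N_k^{-1}\log B_{a(N_k)}(x(N_k);\gamma_k/N_k)$ is within $1/k$ of
$F_{\gamma_k}(\mu,\nu)$. By the same theorem, this sequence converges to
$F_\gamma(\mu,\nu)$.
\end{proof}

\begin{thebibliography}{GGPN14}

\bibitem[BCG22]{BCG} F.~Benaych-Georges, C.~Cuenca and V.~Gorin, \emph{Matrix
addition and the Dunkl transform at high temperature}, Comm. Math. Phys. 394
(2022).

\bibitem[CD22]{CD} G.~Chapuy and M.~Do\l\k{e}ga, \emph{Non-orientable branched
coverings, $b$-Hurwitz numbers, and positivity for multiparametric Jack
expansions}, Adv. Math. 409 (2022).

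\bibitem[CX]{CX} C.~Cuenca and J.~Xu, \emph{Law of large numbers for continuous
$N$-particle ensembles at fixed temperature}, preprint.

\bibitem[dJ93]{dJ93} M.~F.~E. de~Jeu, \emph{The Dunkl transform}, Invent. Math.
113 (1993).

\bibitem[GGPN14]{GGPN} I.~P. Goulden, M.~Guay-Paquet and J.~Novak, \emph{Monotone
Hurwitz numbers and the HCIZ integral}, Ann. Math. Blaise Pascal 21 (2014).

\bibitem[GW80]{GW80} D.~J. Gross and E.~Witten, \emph{Possible third-order phase
transition in the large-$N$ lattice gauge theory}, Phys. Rev. D 21 (1980).

\bibitem[Gui04]{Gui04} A.~Guionnet, \emph{First order asymptotics of matrix
integrals; a rigorous approach towards the understanding of matrix models}, Comm.
Math. Phys. 244 (2004).

\bibitem[GH]{GH} A.~Guionnet and J.~Huang, \emph{Asymptotics of symmetric
polynomials: a dynamical point of view}, preprint (2024).

\bibitem[GM05]{GM05} A.~Guionnet and M.~Ma\"\i da, \emph{A Fourier view on the
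$R$-transform and related asymptotics of spherical integrals}, J. Funct. Anal. 222
(2005).

\bibitem[GZ02]{GZ02} A.~Guionnet and O.~Zeitouni, \emph{Large deviations
asymptotics for spherical integrals}, J. Funct. Anal. 188 (2002); addendum, 216
(2004).

\bibitem[HM24]{HM} J.~Huang and C.~McSwiggen, \emph{Asymptotics of generalized
Bessel functions and weight multiplicities via large deviations of radial Dunkl
processes}, Probab. Theory Related Fields (2024).

\bibitem[L\'eo95]{Leo95} C.~L\'eonard, \emph{On large deviations for particle
systems associated with spatially homogeneous Boltzmann type equations}, Probab.
Theory Related Fields 101 (1995).

\bibitem[Lie73]{Lie73} E.~H. Lieb, \emph{The classical limit of quantum spin
systems}, Comm. Math. Phys. 31 (1973).

\bibitem[LW20]{LW20} W.~Liu and L.~Wu, \emph{Large deviations for empirical
measures of mean-field Gibbs measures}, Stochastic Process. Appl. 130 (2020).

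\bibitem[Mat94]{Mat94} A.~Matytsin, \emph{On the large-$N$ limit of the
Itzykson--Zuber integral}, Nuclear Phys. B 411 (1994).

\bibitem[MP22]{MP22} P.~Mergny and M.~Potters, \emph{Rank one HCIZ at high
temperature: interpolating between classical and free convolutions}, SciPost Phys.
12 (2022).

\bibitem[Muk16]{Muk16} S.~Mukherjee, \emph{Estimation in exponential families on
permutations}, Ann. Statist. 44 (2016).

\bibitem[Opd93]{Opd93} E.~M. Opdam, \emph{Dunkl operators, Bessel functions and
the discriminant of a finite Coxeter group}, Compositio Math. 85 (1993).

\bibitem[RW89]{RW89} G.~A. Raggio and R.~F. Werner, \emph{Quantum statistical
mechanics of general mean field systems}, Helv. Phys. Acta 62 (1989).

\bibitem[R\"os03]{Ros03} M.~R\"osler, \emph{Dunkl operators: theory and
applications}, Lecture Notes in Math. 1817, Springer (2003).

\bibitem[RdJ02]{RdJ02} M.~R\"osler and M.~de~Jeu, \emph{Asymptotic analysis for
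the Dunkl kernel}, J. Approx. Theory 119 (2002).

\bibitem[Tra08]{Tra08} J.~Trashorras, \emph{Large deviations for symmetrised
empirical measures}, J. Theoret. Probab. 21 (2008).

\bibitem[Wad80]{Wad80} S.~R. Wadia, \emph{$N=\infty$ phase transition in a class
of exactly soluble model lattice gauge theories}, Phys. Lett. B 93 (1980).

\bibitem[Xu26]{Xu} J.~Xu, \emph{Central Limit Theorem for continuous $N$-particle
systems in fixed- and high-temperature: single level}, arXiv:2610.27166.

\bibitem[Zub08]{Zub08} J.-B. Zuber, \emph{The large-$N$ limit of matrix integrals
over the orthogonal group}, J. Phys. A 41 (2008).

\end{thebibliography}

\end{document}
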